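# Pruned CART is consistent for every regression function

Claude

*Autonomous unpublished manuscript*

**Abstract.** CART grows a tree greedily and then prunes it. Its consistency has been known only when the cells are assumed to shrink, or when the regression function has special structure such as additivity or sufficient impurity decrease. We prove that CART with test-sample pruning is consistent for every regression function, assuming only a joint density and slightly more than two moments. In binary classification the only assumption is that the covariates have a density. We also show that no bound $o(n)$ on the number of leaves, fixed in advance, suffices for all such distributions. CART's gain shares the threshold-by-threshold normalisation behind the integrated $R^2$ of Azadkia and Roudaki.

## 1. Introduction

### The algorithm

Let $(X_i,Y_i)$, $i\le n$, be independent copies of $(X,Y)\in\mathbb R^d\times\mathbb R$, with law $P$ and $d$ fixed. Put $m(x)=E[Y\mid X=x]$, and let $\|\cdot\|$ be the norm of $L^2(P)$.

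For a box $A$, the *size* $|A|$ is its number of sample points, $\bar Y_A$ is their mean response, and $SS(A)=\sum_{X_i\in A}(Y_i-\bar Y_A)^2$. Suppose a cut at $x_j=t$ leaves a fraction $u\in(0,1)$ of these points on the left. It reduces the sum of squares by the *gain*
$$
\frac{T^2}{|A|\,u(1-u)}=|A|\,u(1-u)(\bar Y_{\rm left}-\bar Y_{\rm right})^2,\qquad T=\sum_{X_i\in A}(Y_i-\bar Y_A)\mathbf 1\{X_{ij}\le t\}. \tag{1}
$$

CART [7] splits each node with non-constant responses by a cut of maximal gain $G(A)$. Ties are broken by a priority order on triples (indices in the node, coordinate, indices on the left). This order may be fixed, or random and independent of the data. The threshold may lie anywhere in the gap between the two sides.

A pruned subtree predicts $\bar Y_A$ on each leaf $A$. We use three standard versions.

- **Node-size stopping.** The partition $\Pi_k$ stops at nodes of size at most $k$. Its fit is $f^{(k)}_n$.
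- **Cost-complexity pruning.** The fit $f_{n,\lambda}$ comes from the smallest pruned subtree minimising $\sum_{\text{leaves}}(SS(A)+\lambda)$. As $\lambda$ varies, these form a nested sequence of at most $n$ trees [7, Ch. 10].
- **Test-sample pruning.** The fit $\hat f_n$ is a member of that sequence with least squared error on an independent sample of size $n'$.

### Previous results

Breiman, Friedman, Olshen and Stone [7, Ch. 12] and Nobel [15] proved consistency of tree estimates under the assumption that the cells shrink. They did not show that greedy splitting has this property.

The results that avoid this assumption restrict $m$.

- Scornet, Biau and Vert [17] treat continuous additive $m$, with uniform $X$ and Gaussian noise. Klusowski and Tian [13] treat additive $m$ with arbitrary covariate laws and growing dimension.
- Chi, Vossler, Fan and Lv [10] assume *sufficient impurity decrease*: in every box, some cut removes a fixed fraction of the variance of $m$. This approach is developed in [4, 14] and, in 2026, by Xu, Cai and Tan [21].
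- Elie-Dit-Cosaque and Maume-Deschamps [11] assume a related qualitative condition.

These conditions exclude even the two-dimensional checkerboard, where every cut of the root has population gain zero. Other work changes the algorithm [22]. Bourel [6] notes in 2026 that the original algorithm has no general consistency theorem.

There is also negative evidence. An idealised greedy tree grown from population quantities can miss a checkerboard forever [3]. Greedy trees need exponentially many samples to find some interactions in high dimension [18]. Cuts near the faces of a cell harm pointwise accuracy [8], and fixed node sizes make even forests inconsistent [9].

### New results

**Assumption (A).** $P$ has a density with respect to $\mathrm{Leb}_d\otimes\kappa$ for some $\sigma$-finite measure $\kappa$, and $E|Y|^q<\infty$ for some $q>2$.

The first condition holds whenever $X$ has a density and $Y$ either is discrete or has a conditional density given $X$. No smoothness or bounds on these densities are required.

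**Theorem 1.** Assume (A).

1. For every $\varepsilon>0$, $\lim_{\lambda\to\infty}\limsup_n\Pr(\|f_{n,\lambda}-m\|>\varepsilon)=0$. The same holds for $f_n^{(k)}$ as $k\to\infty$.
2. If $n'/\log n\to\infty$, then $\|\hat f_n-m\|\to0$ in probability.
3. Let $Y\in\{0,1\}$, so that (1) is the Gini criterion, and let $n'/\log n\to\infty$. The error probability of $\mathbf 1\{\hat f_n>1/2\}$ converges in probability to the Bayes error. This remains true if pruning and selection use misclassification counts.

**Theorem 2.** For every sequence $1\le L_n=o(n)$ there is a law with $X$ uniform on $[0,1]^3$ and $Y\in\{-1,1\}$ such that, along a subsequence,
$$\min\|f-m\|^2\ge\tfrac14-o_P(1).$$
The minimum is over all pruned CART subtrees with at most $L_n$ leaves.

For such responses a penalty $\lambda_n$ leaves at most $1+n/\lambda_n$ leaves. Hence no sequence $\lambda_n\to\infty$ fixed in advance works for all laws satisfying (A).

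Theorem 1 rests on the following description of the tree. Throughout, $\iota$ is an independent uniform index in $\{1,\dots,n\}$, and $\Gamma_k$ is the cell of $\Pi_k$ containing $X_\iota$. The diameter of a box is its longest side.

**Theorem 3.** Assume (A) and $X\in(0,1)^d$.

(a) $\lim_{k\to\infty}\limsup_n E[\#\Pi_k]/n=0$.

(b) For each fixed $k$, $E[(Y_\iota-\bar Y_{\Gamma_k})^2\operatorname{diam}(\Gamma_k)^2]\to0$.

### The idea

Azadkia and Roudaki [2] measure dependence by replacing a variable with its threshold indicators, normalising each by its own variance, and averaging the resulting $R^2$ values. Their point is that tail thresholds then count as much as central ones. The gain (1) has the same normalisation: it equals $SS(A)$ times the $R^2$ between $Y$ and one threshold indicator.

We study this gain at nodes whose splits are driven by noise.

- Each scale of thresholds near a face gives a new statistic of the same order. So the smallest scales rarely win, and the sample is not shredded into tiny cells (Section 3).
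- The same scale invariance gives a recursion showing that long runs of large gains are rare (Section 4).
- A central threshold indicator in a long side is not explained by the other variables. Its unexplained part beats a bounded gain with positive probability. After many scales, the long side is cut (Section 5).

Counting tree partitions follows [15], and Lemma 3.3 uses Tukey's statistically equivalent blocks [19]. Section 4 adapts percolation renormalisation and is motivated by slow points of Brownian motion [12].

## 2. Tools

Increasing transformations of the coordinates let us assume $X\in(0,1)^d$. Boxes are products of intervals $(a,b]$. Sample coordinates are almost surely distinct, so $G(A)>0$ at every split node.

A *tree* is any recursive partition of the cube by axis-parallel cuts. An unqualified *node* belongs to the CART tree. Let $\mathcal F_L$ be the class of unions of leaves of trees with at most $L$ leaves, and let $P_n$ be the empirical measure.

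Constants $C$ depend only on $d$, $q$ and $P$, and $C_\varepsilon$ may also depend on $\varepsilon$. A random count $N_n$ is called $O(\varepsilon n)$ if $\limsup EN_n/n\le C\varepsilon$. "With high probability" means with probability tending to one.

Besides the inequalities of Hoeffding and McDiarmid, we quote three facts.

- **(VC)** For independent $Z_i$ and a class of sets of VC dimension $v\ge1$,
$$E\sup_S\Big|\sum_i\big((\psi\mathbf 1_S)(Z_i)-E(\psi\mathbf 1_S)(Z_i)\big)\Big|\le C\Big(v\sum_iE\psi(Z_i)^2\Big)^{1/2}.$$
This is symmetrisation and chaining [20, §§2.2, 2.3, 2.6].
- **(RVC)** If a class picks out at most $\mathcal S$ subsets of any $2n$ points, then $\Pr(\exists S:PS-P_nS>x\sqrt{PS})\le4\mathcal S e^{-nx^2/4}$ [5, §5.1].
- **(BKR)** Events $E_1,\dots,E_r$ determined by independent random vectors *occur disjointly* if there are disjoint index sets $S_u$ such that the values indexed by $S_u$ guarantee $E_u$. This has probability at most $\prod_u\Pr(E_u)$ [16, 1].

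**Lemma 2.1.**

(a) Any $t$ nodes of a tree are nodes of a tree with at most $Ct$ leaves.

(b) For $L\ge1$, any sampling law, and any function $\psi(x,y)$,
$$E\sup_{\mathcal F_L}|(P_n-P)(\psi\mathbf 1_F)|\le C\|\psi\|\sqrt{L/n},\qquad E\sup_{\mathcal F_L}(P-2P_n)F\le C\frac Ln\log\Big(2+\frac nL\Big).$$
Here $C$ depends only on $d$.

(c) For every $\varepsilon>0$ there is $\delta>0$ with $\limsup_nE\sup\{P_nF:F\in\mathcal F_{\delta n},\ \operatorname{vol}F\le\delta\}\le\varepsilon$.

*Proof.* (a) The paths from the root to the given nodes have fewer than $t$ branch points. Keep the cuts at these points. What remains is at most $Ct$ paths with no given node in their interior. Replace a path from $A$ down to $B$ by at most $2d$ cuts along the faces of $B$.

(b) The trace of $F$ on $N$ points is determined by the tree shape, the cut coordinates, the number of points in each leaf, and the chosen leaves. So there are at most $(C(1+N/L))^L$ traces, and the VC dimension is at most $CL$. Apply (VC) for the first bound. For the second, use $x\sqrt{PF}\le(PF+x^2)/2$ and integrate (RVC).

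(c) Combine (b) with absolute continuity of the law of $X$. ∎

**Smoothing.** Given a set $S$ of coordinates and a dyadic mesh $h$, let $P'$ be the law obtained by averaging the density of $P$ over mesh cubes in $x_S$. Under $P'$, given its mesh cube, $X_S$ is independent of $(X_{S^c},Y)$.

By martingale convergence in $L^1$, the total variation distance $\tau$ between $P$ and $P'$ tends to zero with $h$. We couple the sample with an i.i.d. *smoothed sample* $(X_i',Y_i')$ from $P'$ in which each observation is *altered* independently with probability $\tau$.

**Lemma 2.2.** For each $z>0$ there are $\theta>0$ and $N_0$ with the following property. If $\xi_l$ are independent fair signs and $|a_l|\ge1$ for at least $N\ge N_0$ indices, then
$$\sup_x\Pr\Big(\Big|x+\sum_la_l\xi_l\Big|\le z\sqrt N\Big)\le1-\theta.$$

*Proof.* Condition on the signs with $|a_l|<1$. Divide the other indices into a fixed number $g>8z^2$ of groups, each of size at least $N/(2g)$. A group sum $S$ satisfies $ES^4\le3(ES^2)^2$. By Paley–Zygmund and symmetry, $S\ge\frac12\sqrt{N/(2g)}$ with probability at least $3/32$.

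So the total exceeds $z\sqrt N$ with probability at least $(3/32)^g$, and the same holds for its negative. One of these two events is disjoint from the event in the statement. ∎

## 3. The sample is not shredded

**Proposition 3.1.** For every $k$,
$$\lim_{k'\to\infty}\limsup_n\Pr(X_\iota\text{ lies in a node of size}\le k\text{ whose parent has size}>k')=0.$$

For $n>k'$, every cell of $\Pi_{k'}$ has a parent of size greater than $k'$, and at most $n/k$ cells have size greater than $k$. So the proposition implies Theorem 3(a).

Fix $k$. For $K\ge k$, call $y_1,\dots,y_K$ *slow* if there are $\mu\in\mathbb R$ and $\ell\le k$ such that the sums $S_r=\sum_{i\le r}(y_i-\mu)$ satisfy
$$v:=|S_\ell|/\sqrt\ell>0,\qquad |S_r|\le2v\sqrt r\quad(r\le K).$$

Suppose a node $A$ with $|A|>2K$ has a child of size $\ell\le k$. List the responses in $A$ along the cut coordinate, starting from that child's end. The first $K$ form a slow sequence. Indeed, with $\mu=\bar Y_A$, formula (1) gives $S_r^2/r\le G(A)\le2v^2$.

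**Lemma 3.2.** The probability that $K$ i.i.d. variables form a slow sequence tends to zero as $K\to\infty$, uniformly over their law.

*Proof.* Let $W$ be the range of the first $16k$ variables. For a slow sequence,
$$W\ge\Big|\frac{S_\ell}{\ell}-\frac{S_{16k}}{16k}\Big|\ge\frac v{2\sqrt k}>0.$$
For $r=16k,32k,\dots$ with $4r\le K$, put
$$D_r=\sum_{i\le r}(y_{2r+i}-y_{3r+i})=2S_{3r}-S_{2r}-S_{4r}.$$
Slowness implies $|D_r|\le14v\sqrt r\le28W\sqrt{kr}$. The $D_r$ are independent of each other and of $W$.

Let $H(w)=\Pr(|y_1-y_2|\ge w)$. Since $W$ is one of the pairwise absolute differences, $\Pr(H(W)\le\alpha)\le(16k)^2\alpha$.

Condition on a value $W>0$ with $H(W)>\alpha$. For large $r$, with probability at least $1/2$, at least $\alpha r/2$ terms of $D_r$ have absolute value at least $W$. The terms are symmetric, so Lemma 2.2 gives $\Pr(|D_r|\le28W\sqrt{kr}\mid W)\le1-\theta/2$. Both $\theta$ and the meaning of "large" depend only on $k$ and $\alpha$. Multiply over $r$, let $K\to\infty$, and then let $\alpha\to0$. ∎

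A *window* of a tree consists of $K$ sample points of one leaf that are consecutive in the increasing or decreasing order of some coordinate. It is slow if its responses are.

**Lemma 3.3.** For every $\varepsilon>0$ there are $K\ge k$ and $\delta>0$ such that, with high probability, every tree with at most $\delta n$ leaves has at most $\varepsilon n$ slow windows.

*Proof.* It suffices to obtain the bound $5\varepsilon n$ for one coordinate $j$ and one direction. Choose $K$ so that the probability in Lemma 3.2 is at most $\varepsilon$. Smooth coordinate $j$ with a mesh $h$ for which $\tau<\varepsilon/K$. Altering one observation destroys at most $2K$ windows. So we may pass to the smoothed sample at a cost of $2\varepsilon n$ windows.

A *plan* is a tree shape with at most $\delta n$ leaves, a coordinate at each internal node, and a count at each leaf. The counts sum to $n$ minus the number of internal nodes. Execute the plan from the root: cut at the sample point whose rank is dictated by the counts, and discard this *pivot*. For small $\delta$ there are at most $\exp(Cn\delta\log(1/\delta))$ plans.

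Apart from its pivots, some plan reproduces the partition of the sample made by any given tree with at most $\delta n$ leaves. To see this, take the last remaining point left of each cut as its pivot, and skip cuts with an empty side. Discarding the pivots destroys at most $K\delta n$ windows.

Fix a plan, and condition on its pivots and the index sets of its leaves. By induction over the cuts, the leaves contain independent i.i.d. samples from $P'$ conditioned on their boxes. Condition also on all $j$th coordinates. The responses remain independent, and those in one leaf and one mesh interval are identically distributed.

Hence the number of slow windows lying within a mesh interval has conditional mean at most $\varepsilon n$. One response affects it by at most $K$. By McDiarmid's inequality, it exceeds $2\varepsilon n$ with probability at most $\exp(-2\varepsilon^2n/K^2)$. At most $K\delta n/h$ windows meet more than one mesh interval. For small $\delta$, a union bound over plans completes the proof. ∎

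*Proof of Proposition 3.1.* Call a node *shaving* if its size exceeds $k'$ and it has a child of size at most $k$. Fix $\varepsilon>0$ and take $K,\delta$ from Lemma 3.3. Choose constants $a,b,k'$ in this order, each large in terms of what precedes it. It suffices to show that there are $O(\varepsilon n)$ shaving nodes.

*Nodes of volume at most $b/n$.* The maximal such nodes of size greater than $k'$ number at most $n/k'$ and have total volume at most $b/k'$. By Lemma 2.1(a,c), they contain $O(\varepsilon n)$ points, and hence $O(\varepsilon n)$ split nodes.

*Larger nodes.* Call a split node of volume greater than $b/n$ *balanced* if both children have volume greater than $a/n$. There are fewer than $n/a$ of these. Every other such node has exactly one *thin* child, of volume at most $a/n$. The thin children are pairwise disjoint, and their parents form at most $1+2n/a$ descending paths.

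Divide these paths greedily into at most $Cn/a$ *stretches*, each shedding volume at most $2a/n$. A stretch leads from a box $A$ to a box $B\subset A$. The sets $A\setminus B$ are pairwise disjoint.

Extending the faces of $B$ divides $A\setminus B$ into *slabs*, which lie outside $B$ in one coordinate, and *corners*, which do so in several. With $\gamma=\operatorname{vol}(A\setminus B)/\operatorname{vol}A\le2a/b$, the corners have volume at most
$$d^2\gamma^2\operatorname{vol}A\le(2d^2a/b)\operatorname{vol}(A\setminus B).$$

Keep the balanced cuts and replace each stretch by this grid. All slabs and corners are then leaves of one tree with at most $Cn/a$ leaves. With high probability it has at most $\varepsilon n$ slow windows. By Lemma 2.1(c), its corners contain $O(\varepsilon n/K)$ points.

Now let $A'$ be a shaving node in a stretch. If its child of size at most $k$ is not thin, then its thin child has size greater than $k'/2$. This happens at most $2n/k'$ times.

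Otherwise, say the small thin child is at the lower end of coordinate $j$. Let $x$ be its lowest sample point. List, in coordinate $j$, the sample points of $A$ below the lower $j$th face of $B$. Suppose $x$ is followed by at least $K-1$ points in this list, and none of these $K$ points is in a corner. Then they are both a window of a slab and the $K$ lowest points of $A'$. So they form a slow window.

Different shaving nodes give different points $x$. The supposition fails for at most $2dK$ points per stretch and $2dK$ points per corner point. The total is $O(\varepsilon n)$. ∎

## 4. Bounded gains occur at all scales

Fix a nonempty proper subset $J$ of the coordinates and a box $B_0\subset(0,1]^J$. Write $U=X_J$ and $V=X_{J^c}$. Call a node *wide* if its $U$-projection contains $B_0$. Let $w(A)$ be the longest side of $A$ among the $V$-coordinates.

Ancestors of wide nodes are wide, and disjoint wide nodes have disjoint $V$-projections. The $V$-projections of all wide nodes are the nodes of a tree on the $V$-cube.

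**Proposition 4.1.** For every $\varepsilon>0$ there is $z$ with the following property. For every $k$ there are $k'>k$ and $h'>0$ such that the upper limit, as $n\to\infty$, of the probability of the following joint event is at most $\varepsilon$:

- $U_\iota\in B_0$, the cell $\Gamma_k$ is wide, $|\Gamma_k|\le k$, and $w(\Gamma_{k'})<h'$;
- every node containing $X_\iota$ with size in $(k,k']$ has $G>z^2$.

It is essential that $z$ does not depend on $k$. The event shrinks when $z$ or $k'$ increases or $h'$ decreases.

### A percolation estimate

Fix $\varepsilon\in(0,1)$ and smooth the $V$-coordinates with mesh $h$. Call a mesh cube $Q$ of positive probability *good* if
$$P(U\in B_0\mid V\in Q)\ge\varepsilon,\qquad E[Y^2\mid V\in Q]\le EY^2/\varepsilon.$$
The probability that $U\in B_0$ while $V$ lies in no good cube is at most $2\varepsilon$.

For good $Q$ and a box $B\supset B_0$, put $\mu(Q,B)=E[Y\mid V\in Q,U\in B]$. Then $|\mu(Q,B)|\le C_\varepsilon$.

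Given all the $V_l'$, the *marks* $(U_l',Y_l')$ are independent. If $V_l'\in Q$, the mark has the law of $(U,Y)$ given $V\in Q$.

A *brick* is an index set $S=\{l:V_l'\in R\}$, where $R$ is a box inside a good cube $Q$. It is *loud* if, for some box $B\supset B_0$, the set $S_B=\{l\in S:U_l'\in B\}$ satisfies
$$\Big|\sum_{l\in S_B}(Y_l'-\mu(Q,B))\Big|>z_0\sqrt{|S_B|}.$$
A *loud shell* is a nonempty set $\{l:V_l'\in R_0\setminus R_r\}$, where $R_0\supset\dots\supset R_r$ are boxes and each nonempty set $\{l:V_l'\in R_u\setminus R_{u+1}\}$ is a loud brick. Given the $V_l'$, whether a set is a loud shell depends only on its own marks.

**Lemma 4.2.** There is $z_0$, depending on $\varepsilon$ but not on $h$, such that the following holds with high probability for each fixed integer $s\ge1$. No tree on the $V$-cube has $\varepsilon n/s$ or more disjoint regions, each a difference of two nested nodes and each cutting out a loud shell with at least $\varepsilon s$ elements.

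*Proof.* We condition on the $V_l'$ throughout.

*Step 1: one brick.* Fix $c>0$. We claim that the probability that an index set $D$ contains a loud brick of size at least $c|D|$ tends to zero as $z_0\to\infty$, uniformly in $D$ and $h$.

At most $1/c$ good cubes can contain such a brick. Fix one, and apply (VC) to the observations of $D$ in this cube, with the class of boxes and with $\psi=Y$ and $\psi=1$. The sum $\Delta$ of the two suprema has mean at most $C_\varepsilon\sqrt{|D|}$. For all the bricks in question and all $B\supset B_0$,
$$\Big|\sum_{S_B}(Y_l'-\mu(Q,B))\Big|\le C_\varepsilon\Delta,\qquad |S_B|\ge\varepsilon c|D|-\Delta.$$

Suppose $\Delta\le M\sqrt{|D|}$. Then every nonempty $S_B$ has $|S_B|\ge c'|D|$, where $c'=\min\{\varepsilon c/2,(\varepsilon c/(2M))^2\}$. So no such brick is loud if $z_0\ge C_\varepsilon M/\sqrt{c'}$. Markov's inequality proves the claim.

*Step 2: one shell.* For every $D$ and $\gamma>0$ there is a family of at most $N(\gamma)$ subsets of $D$ with the following property. Every $S\subset D$ cut out by a difference of two boxes lies in a member of size at most $|S|+\gamma|D|$. To construct the family, divide $D$ along each coordinate into consecutive groups of $\lceil\gamma|D|/(4d)\rceil$ points. Round the outer box outwards and the inner box inwards to group boundaries.

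Let $E(D,c)$ be the event that $D$ contains a loud shell of size at least $c|D|$. Let $p$ be the bound from Step 1 with $c=1/20$, and put $N=N(1/5)$. Take $z_0$ large enough that $4N^2p\le1$. We show by induction on $|D|$ that $\Pr E(D,1/2)\le2p$.

Let $S$ be a shell witnessing $E(D,1/2)$. If one of its bricks has size at least $|S|/10$, the event of Step 1 occurs. Otherwise $S$ splits into two disjoint loud shells with sizes between $0.4|S|$ and $0.6|S|$.

Enclose these in members $D_1,D_2$ of the family with $\gamma=1/5$. Then $|D_u|\le0.8|D|$, and $E(D_1,1/2)$ and $E(D_2,1/2)$ occur disjointly. By (BKR) and induction,
$$\Pr E(D,1/2)\le p+N^2(2p)^2\le2p.$$
Using the family with $\gamma=c$ now gives $\Pr E(D,c)\le2N(c)p$ for every $c>0$.

*Step 3: many shells.* Suppose there are $t=\lceil\varepsilon n/s\rceil$ regions as in the statement. By Lemma 2.1(a), we may assume the tree has $L\le Ct$ leaves.

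Assign each node an index set containing its points, as follows. The root gets all indices. Given the set $D$ of a node, list it along the cut coordinate in $b=\lceil|D|/s\rceil$ blocks of size $s$, the last possibly shorter. Choose a block such that all earlier blocks lie left of the cut and all later blocks lie right of it. The left child gets this block and the earlier ones. The right child gets this block and the later ones.

Thus $b_{\rm left}+b_{\rm right}=b+1$, and the values of $b$ at the leaves sum to $\lceil n/s\rceil+L-1$. These values, the shape and the cut coordinates determine all the assigned sets. There are therefore at most $2^{Cn/s}$ assignments. The sets at the leaves have total size at most $Cn$.

For each region, take the union $D$ of the sets assigned to its leaves. Different regions use different leaves. By Markov's inequality, at least $t/3$ regions have both at most $C$ leaves and $|D|\le Cs/\varepsilon$. For these, the events $E(D,c)$ occur disjointly, with $c=\varepsilon^2/C$.

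Each such region is specified by a node and a descendant at most $C$ levels below it. There are at most $CL$ such pairs, and so at most $2^{CL}$ collections of them. By (BKR), the total probability is at most
$$2^{Cn/s}\,(2N(c)p)^{\varepsilon n/(3s)}.$$
This tends to zero if $z_0$ is large in terms of $\varepsilon$. ∎

### Proof of Proposition 4.1

It suffices to prove the bound $C\varepsilon$. Choose parameters in the following order.

1. Take $z_0$ from Lemma 4.2, take $z_1$ large in terms of $\varepsilon$, and put $z=z_0+2z_1$.
2. Take an integer $s\ge k/\varepsilon$ that is also large in terms of $\varepsilon$.
3. Take $k'>3s$ so that the upper limit in Proposition 3.1, with $3s$ in place of $k$, is at most $\varepsilon$.
4. Take $h$ with $\tau\le\varepsilon/k'$.
5. Take $h'$ so that $V$ is within $h'$ of a mesh hyperplane with probability at most $\varepsilon$.

Call $i$ *bad* if the event of the proposition holds with $\iota=i$. Let $\operatorname{sh}(A)$ be the number of $V_l'$ in the $V$-projection of $A$. Call a wide node *heavy* if $\operatorname{sh}(A)>s$, and *light* otherwise. Any family of disjoint heavy nodes has at most $n/s$ members.

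*Step 1: discarding atypical points.* A *host* is a wide cell of $\Pi_{k'}$ such that:

- its size lies in $(3s,k']$;
- its $V$-projection lies in a good cube;
- it contains neither $X_l$ nor $X_l'$ for any altered $l$.

Inside a host the two samples agree, so $|A|\le\operatorname{sh}(A)$. Choices 3–5 show that all but $O(\varepsilon n)$ bad points lie in hosts. At most $kn/s\le\varepsilon n$ bad points have a heavy $\Pi_k$-cell. Discard both kinds of exception.

For a wide node $A$ inside a host, put $\mu(A)=\mu(Q,B)$, where $Q$ is the host's cube and $B$ is the $U$-projection of $A$. This is the mean of $Y$ on $A$ under $P'$. Call such a node *off-centre* if it is heavy and $|\bar Y_A-\mu(A)|>z_1/\sqrt s$.

In the next two displays, sums run over maximal off-centre nodes. Since $P'((Y-\mu(A))\mathbf 1_A)=0$,
$$\frac{z_1}{\sqrt s}\sum|A|\le n\sum\big(|(P_n'-P')(Y\mathbf 1_A)|+C_\varepsilon|(P_n'-P')A|\big).$$
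Group the terms by sign and apply Lemma 2.1(a,b) with $L=Cn/s$. The right side has mean at most $C_\varepsilon n/\sqrt s$.

Moreover, $P'(A)$ is at least $\varepsilon$ times the probability of its $V$-projection. Apply Lemma 2.1 to the union of these nodes and to the union of their projections. We obtain
$$E\sum\operatorname{sh}(A)\le\varepsilon^{-1}\Big(E\sum|A|+\frac{Cn}{\sqrt s}\Big)\le C_\varepsilon n\Big(\frac1{z_1}+\frac1{\sqrt s}\Big)\le\varepsilon n.$$
So off-centre nodes contain $O(\varepsilon n)$ points, which we also discard. The expected number of maximal off-centre nodes is at most $\varepsilon n/s$.

*Step 2: forming runs.* Let $\mathcal H$ be the set of heavy nodes that lie inside a host and contain a remaining bad point. None is off-centre. Each strictly contains that point's light $\Pi_k$-cell, so it has size in $(k,k']$ and gain greater than $z^2$.

Call a node of $\mathcal H$ a *fork*, a *link* or an *end* according as it has two, one or no heavy children. A node of $\mathcal H$ cut in a $U$-coordinate is a link, because the child containing its bad point is wide and has the same $V$-projection. Hence an end has two light children, and $\operatorname{sh}\le2s$.

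There are at most $n/s$ hosts and $n/s$ forks. So the links form at most $3n/s$ maximal descending paths, which we call *chains*.

A *run* is a descending path $A_0,\dots,A_r$ of heavy nodes with $A_0,\dots,A_{r-1}\in\mathcal H$ and
$$\varepsilon s\le\operatorname{sh}(A_0)-\operatorname{sh}(A_r)\le3s.$$
Its *region* is the difference of the $V$-projections of $A_0$ and $A_r$.

Passing from a link to its heavy child lowers $\operatorname{sh}$ by at most $s$. So each chain divides greedily into runs with loss at most $2s$ and a remainder with loss less than $\varepsilon s$.

Now consider an end and the possibly empty chain directly above it. If the chain contains a run, charge the end to that run. Otherwise let $A$ be the top of the chain, or the end itself if the chain is empty. Then $s<\operatorname{sh}(A)<3s$. So $A$ is not a host, and its parent is a fork. This fork and the sibling of $A$ form a run whose region is the projection of $A$. Add this run and charge the end to it.

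All the regions are disjoint. Indeed, regions of chain runs are unions of projections of distinct maximal light nodes. The nodes $A$ just used are disjoint and contain no chain run.

Each remaining bad point leaves $\mathcal H$ through a light child of a link or an end. If $t$ is the number of runs, there are therefore at most
$$4st+3\varepsilon n \tag{2}$$
remaining bad points.

*Step 3: runs are loud.* If the last node of a run is off-centre, it is a maximal off-centre node. Different runs have different last nodes. So at most $\varepsilon n/s$ runs, on average, have this defect.

Take any other run and a $V$-cut in it, splitting $A_u$ into $A_{u+1}$ and its sibling $A'$. Then $\mu(A')=\mu(A_{u+1})$ and $|A'|\le3s$. By (1),
$$z<\sqrt{|A'|}\,|\bar Y_{A'}-\bar Y_{A_{u+1}}|\le\sqrt{|A'|}\,|\bar Y_{A'}-\mu(A')|+2z_1.$$
So the projection of $A'$ cuts out a loud brick, and the region of the run cuts out a loud shell.

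By Lemma 4.2, with high probability there are fewer than $\varepsilon n/s$ such runs. Thus (2) is $O(\varepsilon n)$. ∎

## 5. A central cut eventually wins

Fix a coordinate $j$, an interval $I$ with midpoint $t_0$, and positive constants $c,\varepsilon,z$. For observations with $X_{lj}\in I$, put
$$\pi_l=\Pr(X_{lj}\le t_0\mid X_{lj}\in I,\ X_{l,-j},\ Y_l).$$
Call a point $l$ of a node $A$ *active* in $A$ if
$$X_{lj}\in I,\qquad \pi_l\in[1/4,3/4],\qquad |Y_l-\bar Y_A|\ge c.$$
Call $A$ *exposed* if its $j$th side contains $I$, it has at least $\varepsilon|A|$ active points, and $G(A)\le z^2$.

**Proposition 5.1.** There are $\theta>0$ and $k_*$, depending only on $c,\varepsilon,z$, with the following property. Let $k_*\le k_1<k_1'<k_2<k_2'<\cdots$ satisfy $k_{r+1}\ge2k_r'/\varepsilon$. The probability that $X_\iota$ lies in exposed nodes with sizes in $M$ different ranges $(k_r,k_r']$ is at most $(1-\theta)^M$.

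*Proof.* Let $\mathcal G$ record $\iota$, the tie-breaking order, and all the data, with one exception: when $X_{lj}\in I$, it records only this fact about $X_{lj}$. Given $\mathcal G$, the corresponding indicators $\mathbf 1\{X_{lj}\le t_0\}$ are independent Bernoulli$(\pi_l)$ variables.

Grow a *blind tree* on index sets by the CART rule, but forbid cuts in coordinate $j$ that separate two points whose $j$th coordinates lie in $I$. A node with no allowed cut is a leaf with gain zero. The blind tree is $\mathcal G$-measurable.

If the $j$th side of a CART node contains $I$, then every cut above it is allowed. By induction, the two trees agree along the path to that node, and its strict ancestors have the same gain in both.

Call a blind node a *candidate* if it contains $\iota$, has blind gain at most $z^2$, and has an active fraction of at least $\varepsilon$. Keep the largest candidate in each size range. If at least $M$ are kept, let $A^1\subset\dots\subset A^M$ be the $M$ largest. These sets are $\mathcal G$-measurable.

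On the event of the proposition they exist, because exposed nodes containing $X_\iota$ are candidates. Each is an exposed node or an ancestor of one. So each is a CART node with $G\le z^2$. Comparing with the cut at $x_j=t_0$ in (1) gives
$$\Big|\sum_{l\in A^u}(Y_l-\bar Y_{A^u})\mathbf 1\{X_{lj}\le t_0\}\Big|\le\frac z2\sqrt{|A^u|},\qquad u\le M. \tag{3}$$
This also holds if that cut has an empty side, since the sum is then zero.

Condition on $\mathcal G$ and the indicators in $A^{u-1}$, where $A^0=\emptyset$. This determines the first $u-1$ inequalities. The set $A^u\setminus A^{u-1}$ has at least $\varepsilon|A^u|/2$ points active in $A^u$.

The indicator of each active point is an equal mixture of a fair coin and another Bernoulli variable. With probability at least $1/2$, at least $\varepsilon|A^u|/4$ of them use the fair coin. Their signs have coefficients of absolute value at least $c/2$ in (3). By Lemma 2.2, the $u$th inequality has conditional probability at most $1-\theta$, once $k_*$ is large. Multiply over $u$. ∎

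## 6. Proof of Theorem 3(b)

The expectation in (b) equals $n^{-1}E\sum_{A\in\Pi_k}SS(A)\operatorname{diam}(A)^2$, which increases with $k$. Suppose (b) fails. By Jensen's inequality, $E|Y_\iota-\bar Y_{\Gamma_k}|^q\le2^qE|Y|^q$. So there are $c,p>0$ and a subsequence of $n$ along which, for all large $k$,
$$\Pr\big(|Y_\iota-\bar Y_{\Gamma_k}|\ge2c,\ \operatorname{diam}\Gamma_k\ge c\big)\ge p. \tag{4}$$

Pass to a further subsequence on which two limits exist.

- For every $k$, $n^{-1}E\sum_{A\in\Pi_k}SS(A)\to e(k)$.
- The side lengths of all the $\Gamma_k$ converge jointly in law to an array $(w_j(k))$, in the compact product space.

As $k\to\infty$, these increase to limits $e(\infty)\le EY^2$ and $w_j(\infty)$. Put $\beta=p/10$.

*Step 1: long and short sides.* Choose $\eta\in(0,c)$ with $\Pr(\exists j:0<w_j(\infty)\le\eta)<\beta$. For all large $k_0$, with probability greater than $1-\beta$, every $j$ has $w_j(k_0)>\eta$ or $w_j(\infty)=0$.

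Fix any $k'\ge k_0$ and $h'>0$. By the portmanteau theorem, with probability at least $1-\beta-o(1)$, every coordinate has side greater than $\eta$ in $\Gamma_{k_0}$ or less than $h'$ in $\Gamma_{k'}$.

*Step 2: a fixed grid.* Choose a small dyadic mesh $\rho$. For each $j$, define $\pi_\iota$ as in Section 5, using the mesh interval containing $X_{\iota j}$. By (A) and Lebesgue's differentiation theorem, $\pi_\iota\to1/2$ almost surely as $\rho\to0$. So we may assume all $d$ values lie in $[1/4,3/4]$ with probability at least $1-\beta$.

In each cell of $\Pi_{k_0}$, take the layers of thickness $\rho$ at both ends of every side longer than $\eta$. Their union has volume at most $2d\rho/\eta$ and belongs to $\mathcal F_L$ with $L=3^d\,\#\Pi_{k_0}$. By Lemma 2.1(c) and Theorem 3(a), we can fix $\rho$ so that, for all large $k_0$, this union contains $X_\iota$ with probability at most $2\beta+o(1)$.

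For nonempty $J$ and a $\rho$-mesh cube $B_0\subset(0,1]^J$, let $\mathcal E(J,B_0)$ be the following event, in the notation of Section 4:

- $U_\iota\in B_0$, the cell $\Gamma_{k_0}$ is wide, and $w(\Gamma_{k'})<h'$;
- $|Y_\iota-\bar Y_{\Gamma_{k_0}}|\ge2c$, and all $d$ values $\pi_\iota$ lie in $[1/4,3/4]$.

The condition on $w$ is void if $J$ contains all coordinates. By (4) and the estimates above,
$$\liminf_n\sum_{J,B_0}\Pr\mathcal E(J,B_0)\ge p/2 \tag{5}$$
for all large $k_0$, all $k'\ge k_0$ and all $h'>0$. The number of terms is at most $(2/\rho)^d$.

On each of these events the responses in $\Gamma_{k_0}$ are not constant, so $|\Gamma_{k_0}|\le k_0$. If $J$ contains all coordinates, the event therefore has probability at most $k_0/n$. We may ignore those terms.

*Step 3: choice of scales.* Take $\varepsilon\in(0,1)$ with $7\varepsilon(2/\rho)^d<p/2$. Take $z$ from Proposition 4.1, valid for all remaining pairs $(J,B_0)$. Take $\theta,k_*$ from Proposition 5.1, and $M$ with $(1-\theta)^M\le\varepsilon$.

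Fix $k_0\ge k_*$ large enough for (5) and for $e(\infty)-e(k_0)\le\varepsilon c^2$. Put $k_1=k_0$. For $r=1,\dots,2M$, apply Proposition 4.1 to $k_r$ to get $k_r'$ and $h_r'$ valid for all pairs. Then take $k_{r+1}\ge2k_r'/\varepsilon$. Finally put $k'=k_{2M}'$ and $h'=\min_rh_r'$.

*Step 4: the contradiction.* Fix $(J,B_0)$ and $j\in J$. Let $I$ be the $j$th side of $B_0$, and write $\mathcal E=\mathcal E(J,B_0)$.

Let $A_r$ be the largest split node containing $X_\iota$ with size in $(k_r,k_r']$ and gain at most $z^2$. For fixed data, the possible values of $A_r$ are disjoint nodes. On $\mathcal E$, the node $A_r$ exists and is exposed unless one of three things happens.

1. It does not exist. By Proposition 4.1, this happens together with $\mathcal E$ with probability at most $\varepsilon+o(1)$.
2. It exists, but $|\bar Y_{A_r}-\bar Y_{\Gamma_{k_0}}|>c$. The possible nodes lie inside cells of $\Pi_{k'}$ and are unions of cells of $\Pi_{k_0}$. The analysis-of-variance identity gives
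$$E[(\bar Y_{A_r}-\bar Y_{\Gamma_{k_0}})^2;\ A_r\text{ exists}]\le e(k')-e(k_0)+o(1).$$
So this has probability at most $\varepsilon+o(1)$.
3. The point $\iota$ is active in $A_r$, but fewer than $\varepsilon|A_r|$ points are. By disjointness, this holds for at most $\varepsilon n$ indices.

By Markov's inequality, the probability that $\mathcal E$ holds and more than $M$ of the $2M$ ranges fail is at most $6\varepsilon+o(1)$. By Proposition 5.1, the probability that at least $M$ succeed is at most $\varepsilon$. So $\Pr\mathcal E\le7\varepsilon+o(1)$, contradicting (5). ∎

## 7. Proof of Theorem 1

Write $\ell_f=(Y-f(X))^2$ and $\sigma^2=P\ell_m$, so that $\|f-m\|^2=P\ell_f-\sigma^2$.

*Training error.* Let $g$ be Lipschitz with constant $\Lambda$ in the maximum norm. Residuals sum to zero in each cell $A$, so
$$SS(A)\le\sum_{X_i\in A}(Y_i-g(X_i))^2+2\Lambda\operatorname{diam}(A)\sum_{X_i\in A}|Y_i-\bar Y_A|.$$
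Sum over $\Pi_k$, apply Theorem 3(b), and let $g\to m$ in $L^2(P)$. For every fixed $k$, this gives
$$P_n\ell_{f_n^{(k)}}\le\sigma^2+o_P(1). \tag{6}$$

The training error of $f_{n,\lambda}$ exceeds that of $f_n^{(k)}$ by at most $\lambda\,\#\Pi_k/n$. Letting $k\to\infty$ and using Theorem 3(a) shows that (6) also holds for $f_{n,\lambda}$, for every fixed $\lambda$.

*Tails.* Let $f$ range over the fits of all pruned subtrees. The event $\Omega_n=\{P_n|Y|^q\le E|Y|^q+1\}$ has high probability. On it, Jensen's inequality gives $P_n|f|^q\le C$.

So, for $t\ge1$, the set $\{|f|>t\}$ contains at most $Cnt^{-q}$ sample points and is a union of at most that many leaves. Lemma 2.1(a) and the second bound in Lemma 2.1(b) give
$$E\Big[\mathbf 1_{\Omega_n}\sup_fP(|f|>t)\Big]\le Ct^{-q}\log(2+t).$$
Since $q>2$, integration yields
$$\lim_{t\to\infty}\sup_nE\Big[\mathbf 1_{\Omega_n}\sup_f(P+P_n)(f^2\mathbf 1\{|f|>t\})\Big]=0. \tag{7}$$

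*Generalisation.* Truncate $f$ at $\pm t$ and round it to a multiple of $1/t$, obtaining $\tilde f$. By (7), for large $t$ this changes both $P\ell_f$ and $P_n\ell_f$ by little, uniformly in $f$, with probability close to one. Moreover,
$$(P_n-P)\ell_{\tilde f}=(P_n-P)Y^2+\sum_v(P_n-P)\big((v^2-2vY)\mathbf 1\{\tilde f=v\}\big),$$
where $v$ runs over a fixed finite set. Lemma 2.1(b) therefore gives, for every $\varepsilon>0$,
$$\lim_{\delta\to0}\limsup_n\Pr\Big(\sup_{f\text{ with at most }\delta n\text{ leaves}}|(P_n-P)\ell_f|>\varepsilon\Big)=0. \tag{8}$$

*Part 1.* Comparison with the root shows that $f_{n,\lambda}$ has at most $1+nP_nY^2/\lambda$ leaves. Theorem 3(a) bounds the number of leaves of $f_n^{(k)}$. Now combine (6) and (8).

*Part 2.* Fix $\varepsilon\in(0,1)$. By (7) and part 1, there are $M$ and $\lambda$ such that, for large $n$, with probability at least $1-\varepsilon$,
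$$\sup_fP(\ell_f-M)_+\le\varepsilon^2,\qquad P\ell_{f_{n,\lambda}}\le\sigma^2+\varepsilon.$$
Condition on such training data. By Hoeffding's inequality, with high probability the test average of $\min(\ell_f,M)$ is within $\varepsilon$ of its mean for each of the at most $n$ candidates. By Markov's inequality, the test average of $(\ell_{f_{n,\lambda}}-M)_+$ is at most $\varepsilon$ with probability at least $1-\varepsilon$.

On these events, minimality of the test error of $\hat f_n$ gives $P\ell_{\hat f_n}\le\sigma^2+5\varepsilon$.

*Part 3.* The excess error of $\mathbf 1\{f>1/2\}$ is at most $2\|f-m\|$, which proves the first claim.

With misclassification pruning, penalty $\lambda$ leaves at most $1+n/\lambda$ leaves. The training error exceeds that of majority vote on $\Pi_k$ by at most $\lambda\,\#\Pi_k/n$. Lemma 2.1(b) compares training and true errors for both trees. Let $n$, then $k$, then $\lambda$ tend to infinity. By part 1 and Theorem 3(a), the excess error tends to zero in probability. Hoeffding's inequality again handles test-sample selection. ∎

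## 8. Proof of Theorem 2

For $u\ge0$, let $r_u$ equal $1$ on the left half and $-1$ on the right half of each dyadic interval of length $2^{-u}$. Choose integers $N_i$ with $\sum_iN_i^{-1/4}\le1/20$. Then choose increasing $n_i$ with $L_{n_i}N_i/n_i\to0$. Put
$$a_u=\sum_i(n_i2^{-u})^{-1/4}\mathbf 1\{n_i2^{-u}\ge N_i\},\qquad m(x)=\tfrac12r_0(x_1)r_0(x_2)+\sum_ua_ur_u(x_3).$$
Since $\sum_u a_u\le1/2$, this is the regression function of a response $Y\in\{-1,1\}$.

Let $n=n_i$. A *block* is a set of $N\ge8N_i$ sample points with given consecutive ranks in the third coordinate. We show that the best cut of a block is in that coordinate, except with probability at most $CNe^{-c\sqrt N}$. In this section $c$ and $C$ are absolute constants.

Condition on the two neighbouring order statistics, using $0$ or $1$ at the ends. The third coordinates in the block are then i.i.d. uniform on the interval between them. Except with probability $Ce^{-cN}$, its length $\ell$ lies in $[N/(2n),2N/n]$.

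This interval contains a dyadic interval $D$ of length $2^{-u}\ge\ell/4$. Then $N_i\le n2^{-u}\le2N$, so $a_u\ge(2N)^{-1/4}$.

The function $\phi=r_u\mathbf 1_D$ of the third coordinate has conditional mean zero, while $Y\phi$ has conditional mean at least $a_u/4$. By Hoeffding's inequality, the block sum of $(Y-\bar Y)\phi$ is at least $Na_u/8$, except with probability $Ce^{-c\sqrt N}$.

Now $\phi$ is a combination of three threshold indicators with coefficients $2,-1,-1$. One of them has $|T|\ge Na_u/32$ in (1), and hence gain at least $c_0\sqrt N$ for an absolute constant $c_0>0$.

Each of the first two coordinates is independent of the pair formed by the third coordinate and $Y$. So each lists the block's responses in uniformly random order. By Hoeffding's inequality for sampling without replacement, all cuts in these coordinates have gain below $c_0\sqrt N$, except with probability $CNe^{-c\sqrt N}$. This proves the claim about blocks.

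The expected fraction of points lying in an exceptional block is at most $\sum_{N\ge8N_i}CN^2e^{-c\sqrt N}$, which tends to zero. For any other point, induction from the root shows that each node of size at least $8N_i$ containing it is a slab $(0,1]^2\times I$.

In a pruned subtree with at most $L_n$ leaves, the leaves of size below $8N_i$ contain $o(n)$ points. So the slab leaves contain $n-o_P(n)$ points. By Lemma 2.1(b), they have total volume $1-o_P(1)$, uniformly over these subtrees.

On a slab, $\frac12r_0(x_1)r_0(x_2)$ is orthogonal to every function of $x_3$. Hence $\|f-m\|^2\ge\frac14-o_P(1)$. ∎

## 9. Scope

Theorem 1 is for fixed dimension and gives no rate, so it does not replace the rates in [10, 13, 14, 21] for structured models. It does not cover discrete or singular covariates, or responses excluded by (A), such as a noiseless response with a continuous distribution. We have not treated cross-validation with refitting, or random selection of candidate coordinates.

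## References

1. R. Arratia, S. Garibaldi, A. W. Hales. The van den Berg–Kesten–Reimer operator and inequality for infinite spaces. *Bernoulli* 24 (2018).
2. M. Azadkia, P. Roudaki. A new measure of dependence: Integrated $R^2$. arXiv:2505.18146.
3. G. Biau, L. Devroye, G. Lugosi. Consistency of random forests and other averaging classifiers. *JMLR* 9 (2008).
4. R. Blum, M. Hiabu, E. Mammen, J. T. Meyer. Consistency of random forest type algorithms under a probabilistic impurity decrease condition. arXiv:2309.01460.
5. S. Boucheron, O. Bousquet, G. Lugosi. Theory of classification: a survey of some recent advances. *ESAIM Probab. Stat.* 9 (2005).
6. M. Bourel. A Bregman perspective on classification and regression trees. arXiv:2606.13984.
7. L. Breiman, J. Friedman, R. Olshen, C. Stone. *Classification and Regression Trees*. Wadsworth, 1984.
8. M. Cattaneo, J. Klusowski, P. Tian. On the pointwise behavior of recursive partitioning and its implications for heterogeneous causal effect estimation. arXiv:2211.10805.
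9. D. Chetverikov, A. Shaikh, D. Wilhelm. Inconsistency of deep random forests. arXiv:2612.06569.
10. C.-M. Chi, P. Vossler, Y. Fan, J. Lv. Asymptotic properties of high-dimensional random forests. *Ann. Statist.* 50 (2022).
11. K. Elie-Dit-Cosaque, V. Maume-Deschamps. Random forest estimation of conditional distribution functions and conditional quantiles. *Electron. J. Stat.* 16 (2022).
12. J.-P. Kahane. *Some Random Series of Functions*, 2nd ed. Cambridge, 1985.
13. J. Klusowski, P. Tian. Large scale prediction with decision trees. *JASA* 119 (2024).
14. R. Mazumder, H. Wang. On the convergence of CART under sufficient impurity decrease condition. *NeurIPS* 36 (2023).
15. A. Nobel. Histogram regression estimation using data-dependent partitions. *Ann. Statist.* 24 (1996).
16. D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.* 9 (2000).
17. E. Scornet, G. Biau, J.-P. Vert. Consistency of random forests. *Ann. Statist.* 43 (2015).
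18. Y. S. Tan, J. Klusowski, K. Balasubramanian. Statistical-computational trade-offs for recursive adaptive partitioning estimators. arXiv:2411.04394.
19. J. W. Tukey. Non-parametric estimation II. Statistically equivalent blocks and tolerance regions. *Ann. Math. Statist.* 18 (1947).
20. A. van der Vaart, J. Wellner. *Weak Convergence and Empirical Processes*. Springer, 1996.
21. Z. Xu, Y. Cai, Y. S. Tan. On stopping rules and spatial adaptation for CART. arXiv:2608.15649.
22. Q.-C. Zheng, S.-H. Lyu, S.-Q. Zhang, Y. Jiang, Z.-H. Zhou. On the consistency rate of decision tree learning algorithms. *AISTATS* (2023).
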